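\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
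\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\RPsi}{\mathrm R\Psi}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\title{The Kottwitz conjecture at the boundary, in the derived category and at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the restriction to each boundary stratum of the nearby cycles of the intersection complex of a minimally compactified Shimura variety. It is a direct sum of shifted nearby cycles of automorphic local systems on the stratum, in the derived category and with its full Galois action. The Shimura datum and the level at $p$ are arbitrary. The normal integral models need only be stratified and carry the prime-to-$p$ Hecke correspondences. Stroh had computed the class of this complex in a Grothendieck group, for Siegel varieties with parahoric level.
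\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The factor at $p$ of the zeta function of a Shimura variety $X$ is studied through the special fibre of an integral model. If the model is smooth and proper, this is a matter of counting points, as Kottwitz did for PEL varieties \cite{Ko}. In general two local problems come first.

If $X$ is not proper, one works with the intersection complex of the minimal compactification $j:X\hookrightarrow X^*$, and one needs its stalks at the boundary. Starting from a theorem of Pink \cite{P2}, Morel computed their Euler characteristics at primes of good reduction \cite{Mo1,Mo2}. If the reduction is bad, one needs the stalks of the nearby cycles. For parahoric level, Haines and Ng\^o \cite{HN} proved Kottwitz's conjecture that the semisimple trace of Frobenius on these stalks is a Bernstein function.

Stroh treated the two problems together for Siegel varieties with parahoric level. His main theorem \cite[Th.~9.2]{St1} expresses the restriction of $j_{!*}\RPsi$ to a boundary stratum through the nearby cycles of that stratum. It is an equality in the Grothendieck group of perverse Weil sheaves. It therefore sees neither the individual cohomology sheaves nor the monodromy.

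Lan and Stroh then proved that nearby cycles commute with $j_!$, $j_*$ and $j_{!*}$ on models of PEL and Hodge type \cite{LS1,LS2}. They also extended the formulas of Pink and Morel, under an assumption on the integral boundary charts \cite{LS3}; Morel's formula remains there an equality in a Grothendieck group. For abelian type, Wu proved the commutation at all levels, and Pink's formula when the level at $p$ is an intersection of quasi-parahoric subgroups \cite{Wu}. All these proofs use toroidal compactifications of the integral models.

In this article we determine the complex itself, with no restriction on the type of the Shimura datum or on the level at $p$. Let $d=\dim X$, and let $\cF(V)$ be the local system attached to an algebraic representation $V$. Let $\cX^*$ be a normal model of $X^*$ belonging to a tower in which the boundary strata and the prime-to-$p$ Hecke correspondences extend (Definition~\ref{def:hecke}). For a boundary stratum $i:\cZ\hookrightarrow\cX^*$ of codimension $c$, Theorem~\ref{thm:main} gives a Galois-equivariant isomorphism in the derived category
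\[
i^*j_{!*}\RPsi\bigl(\cF(V)[d]\bigr)\ \simeq\ \bigoplus_{n=0}^{c-1}\RPsi_{\cZ}\bigl(\cI^n_Z(V)\bigr)[d-n].
\]
The $\cI_Z^n(V)$ are automorphic local systems on the stratum, defined over the reflex field and independent of $p$ and of the model. Stroh's theorem follows by taking Euler characteristics and inserting Morel's formula.

The result applies to the known models of Hodge and abelian type, at every prime and every level. It also applies to every Shimura variety, including those of types $E_6$ and $E_7$, at almost all primes $p$ and arbitrarily deep level at $p$. We do not construct models for the exceptional types at the remaining primes.

The proof uses neither local models nor integral toroidal compactifications. Its tool is the local Hecke operator of Looijenga \cite{Lo}, which fixes a stratum and contracts a complex neighbourhood onto it. We show that this operator also contracts the whole $p$-adic tube of each point of the stratum. On the cohomology of the tube relative to the stratum it is therefore nilpotent. It is also injective, because its degree is prime to $\ell$. Hence nearby cycles commute with restriction to the stratum, even with integral coefficients (Sections~\ref{sec:contr}, \ref{sec:hecke} and~\ref{sec:restr}). The use of contracting correspondences in $\ell$-adic cohomology is inspired by Fujiwara \cite{Fu} and Varshavsky \cite{Va}.

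In Section~\ref{sec:split} the same operator splits the restriction of the intersection complex to a stratum over the reflex field. There we borrow from Looijenga and Rapoport \cite{LR} the idea of reading off its eigenvalues on a toroidal resolution, where they behave like weights.

\section{Nearby cycles and contractions}\label{sec:contr}

Throughout the article $\ell\neq p$ are primes, $\Lambda$ is the ring of integers of a finite extension of $\Q_\ell$, and direct images are derived.

We begin with a general vanishing criterion. In this section $\cO$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\varpi$ and algebraically closed residue field. Let $\cX$ be a normal flat $\cO$-scheme of finite type, $\cZ$ a reduced closed subscheme, and $x$ a closed point of the special fibre of $\cZ$. Let $(R,\fm)$ be the henselization of $\cX$ at $x$, and let $I\subset R$ be the ideal of $\cZ$.

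Consider two \'etale neighbourhoods $\cU_1,\cU_2$ of $x$ and a finite $\cO$-morphism $\phi:\cU_1\to\cU_2$ with $\phi^{-1}(x)=\{x\}$. It induces a local endomorphism $\phi^*$ of $R$.

\begin{definition}
We call $\phi$ a \emph{contraction onto $\cZ$} if, for every $N$, we have $(\phi^*)^m(I)\subset\fm^N$ for all large $m$.
\end{definition}

This can be checked at a generic point of $\cZ$, which for us will have characteristic zero.

\begin{lemma}\label{lem:chev}
Suppose that $\phi^*$ preserves $I$ and induces the identity of $R/I$. Suppose also that $\phi^*$ is nilpotent on $\fp R_\fp/\fp^2R_\fp$ for some minimal prime $\fp$ of $I$. Then $\phi$ is a contraction onto $\cZ$.
\end{lemma}

\begin{proof}
Choose $e$ with $(\phi^*)^e(\fp)\subset\fp^2R_\fp$. Then $(\phi^*)^{em}(I)\subset\fp^{2^m}R_\fp$ for all $m$. Since $R$ is normal and excellent, its completion $\hat R$ is a domain. The ideals $J_m=(\phi^*)^m(I)\hat R$ decrease. Their intersection is zero, by Krull's theorem applied to the localization of $\hat R$ at a prime above $\fp$. By Chevalley's lemma \cite[Ch.~VIII, Th.~13]{ZS}, a decreasing sequence of ideals with zero intersection in a complete noetherian local ring tends to zero. Thus $J_m\subset\fm^N\hat R$ for large $m$.
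\end{proof}

We shall use Berkovich's comparison theorem \cite[Th.~3.1, Cor.~3.5]{B2}. Let $Y$ be a closed subscheme of the special fibre of an $\cO$-scheme of finite type, and let $]Y[$ be its tube in the geometric analytic generic fibre. For a constructible complex $A$ on the generic fibre, with finite coefficients of order prime to $p$, there is a functorial isomorphism
\begin{equation}\label{eq:berk}
\mathrm R\Gamma(Y,\RPsi A)\simeq \mathrm R\Gamma(\,]Y[\,,A).
\end{equation}
In particular the right-hand side has finite cohomology.

\begin{proposition}\label{prop:vanish}
Let $\phi$ be a contraction onto $\cZ$. Let $A$ be a bounded constructible $\Lambda$-complex on the generic fibre of $\cX$, zero on the generic fibre of $\cZ$. If $A|_{\cU_2}$ is a direct summand of $\phi_*(A|_{\cU_1})$, then $(\RPsi A)_x=0$.
\end{proposition}

\begin{proof}
By Nakayama's lemma we may replace $A$ by its derived reduction modulo the maximal ideal of $\Lambda$. Put $H^n=(\mathrm R^n\Psi A)_x$, a finite group. Nearby cycles commute with finite direct images, and $\phi^{-1}(x)=\{x\}$. So the split injection $A\to\phi_*A$ induces an injective endomorphism $\theta$ of $H^n$. It suffices to show that each class is killed by a power of $\theta$.

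The tube $T=\,]x[$ is the same in $\cX$, $\cU_1$ and $\cU_2$, so $\phi$ induces an endomorphism of $T$. By \eqref{eq:berk} we have $H^n=H^n(T,A)$. The map $\theta$ is the pull-back by $\phi$, followed by the adjoint morphism $\phi^*A\to A$.

The elements of $R$ are analytic functions on $T$, bounded by $1$. For $r\geq1$ put
\[
B_r=\{y\in T:\ |f(y)|\leq|\varpi|^{1/r}\text{ for all }f\in\fm\}.
\]
Since $\phi^*$ is local, $\phi(B_r)\subset B_r$. Let $\Spec R_0$ be an affine neighbourhood of $x$, and let $f_1,\dots,f_s$ generate the ideal of $x$ in $R_0$. Then $B_r$ is the tube of the whole special fibre of $\Spec R_0[f_1^r/\varpi,\dots,f_s^r/\varpi]$. Hence $B_r$ is compact, and the groups $H^n(B_r,A)$ are finite by \eqref{eq:berk}. The $B_r$ exhaust $T$, and each lies in the interior of the next. It follows that $H^n=\varprojlim_rH^n(B_r,A)$. As $H^n$ is finite, we can fix $r$ such that $H^n\to H^n(B_r,A)$ is injective.

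The sets
\[
B_{r,\varepsilon}=\{y\in B_r:\ |f(y)|\leq\varepsilon\text{ for all }f\in I\},\qquad\varepsilon>0,
\]
form a basis of neighbourhoods in $B_r$ of the zero locus of $I$, on which $A$ vanishes. Let $\alpha\in H^n$. By the continuity theorem \cite[Prop.~4.3.5]{B1}, $\alpha$ restricts to zero on some $B_{r,\varepsilon}$. Choose $N$ with $|\varpi|^{N/r}\leq\varepsilon$, and then $m$ with $(\phi^*)^m(I)\subset\fm^N$. We get $\phi^m(B_r)\subset B_{r,\varepsilon}$. Thus $\theta^m\alpha$ restricts to zero on $B_r$, and $\theta^m\alpha=0$.
\end{proof}

\section{Compactifications of Shimura varieties}\label{sec:cpt}

The facts recalled in \ref{ss:coef}--\ref{ss:tor} concern characteristic zero only. They are proved in \cite[Ch.~III]{AMRT} and \cite[Ch.~3, 4, 6, 7, 9, 12]{P1}; see also \cite[\S3]{P2}.

\subsection{Shimura varieties and coefficient systems}\label{ss:coef}

Fix a Shimura datum with group $G$ and reflex field $E$, and a neat compact open subgroup $K\subset G(\Af)$. Let $X=X_K$ be the canonical model over $E$, and $d$ its dimension. The components of $X(\C)$ are quotients $\Gamma\backslash D$ of a hermitian symmetric domain by neat arithmetic groups.

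A \emph{coefficient module} is a finitely generated $\Lambda$-module $L$ with a continuous action of $K$ that is trivial on $K\cap Z_G(\Q)$, where $Z_G$ is the centre of $G$. It defines a lisse sheaf $\cF(L)$ on $X$.

The letter $V$ denotes an algebraic $\Qlb$-representation of $G$ that is trivial on $K\cap Z_G(\Q)$. It contains a lattice stable under $K$, acting through $G(\Q_\ell)$, and so defines a lisse sheaf $\cF(V)$. By Borel's density theorem, the Zariski closure of the monodromy contains the image of $G^{\rm der}$. Hence $\cF(V)$ is semisimple, both over $E$ and geometrically.

\subsection{Minimal compactification}\label{ss:min}

Let $j:X\hookrightarrow X^*$ be the minimal compactification over $E$. It is normal and is stratified by smooth subvarieties. Write $X^{(n)}$ for the union of the strata of dimension $n$, and $X^{\leq n}$ for the closed union of those of dimension at most $n$. We normalize the intersection complex by
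\[
\IC(V)=j_{!*}(\cF(V)[d])[-d].
\]

A boundary stratum $Z$ is attached to a rational boundary component $D_Z$ and an element of $G(\Af)$. When studying one stratum, we conjugate $K$ so that this element is $1$. Let $Q$ be the parabolic subgroup stabilizing $D_Z$, and $N$ its unipotent radical. Pink defines normal subgroups $U\subset N\subset P$ of $Q$ and an open convex cone $C$ in the vector space $U(\R)$.

The group $G_Z=P/N$ carries a Shimura datum in Pink's sense. Let $M$ be its Shimura variety, of level the image of $K\cap P(\Af)$. There is a finite \'etale surjection $M\to Z$ over $E$.

\begin{definition}
A lisse sheaf on $Z$ is \emph{automorphic} if it is a direct summand of the direct image from $M$ of a sheaf $\cF(V')$, where $V'$ is an algebraic representation of $G_Z$.
\end{definition}

Automorphic sheaves are semisimple, by the argument of \ref{ss:coef}. They form a full abelian subcategory of the lisse sheaves, stable under subquotients.

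There is a rational cocharacter $\lambda$ of $Q\cap G^{\rm der}$ whose centralizer is a Levi subgroup of $Q$, such that $\lambda(t)$ acts by $t^2$ on $U$ and by $t$ on $N/U$. For $t>0$ it acts trivially on $D_Z$.

The complex points of $Z$ are classes $[z,y]$, with $z$ a point of a boundary component stabilized by $Q$ and $y\in P(\Af)$. The class depends only on $y$ modulo $N(\Af)$, so we may take $y$ to commute with $\lambda$. A basis of neighbourhoods of $[z,y]$ in $X^*(\C)$ consists of quotients $\Gamma_z\backslash\Omega$. Here $\Gamma_z$ is the stabilizer of $z$ in $\Gamma=\mathrm{Stab}_{G(\Q)}(D)\cap yKy^{-1}$, and $\Omega$ is a neighbourhood of $z$ in the Satake topology, stable under $\Gamma_zN(\R)$. The stratum and these neighbourhoods depend on $K$ only through $K\cap Q(\Af)$.

For $g\in G(\Af)$ put $K(g)=K\cap gKg^{-1}$. The Hecke correspondence of $g$ consists of the two finite maps
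\[
c_1,c_2:X^*_{K(g)}\longrightarrow X^*,\qquad c_1[x,y]=[x,y],\quad c_2[x,y]=[x,yg].
\]
They are \'etale over $X$, and they send each stratum into a stratum of the same dimension.

\subsection{Toroidal compactifications}\label{ss:tor}

Choose a smooth projective toroidal compactification $J:X\hookrightarrow\bar X$ over $E$, whose boundary has strict normal crossings. Let $\pi:\bar X\to X^*$ be the canonical map. Fix $Z$ and put $Y=\pi^{-1}(Z)$. The strata $S$ of $Y$ correspond to the cones of the fan whose interior lies in $C$. After barycentric subdivision each such cone has a ray in $C$, so that $Y$ is a divisor in an open subset of $\bar X$. The closure $\bar S$ of $S$ in $Y$ is smooth, and proper over $Z$.

The mixed Shimura variety $\Xi$ of $P$ is a torsor under a split torus over a variety $B$. The map $f:B\to M$ is a torsor under an abelian scheme, with
\[
\mathrm R^bf_*\Qlb=\cF\bigl({\textstyle\bigwedge^b}\Lie(N/U)^\vee\bigr).
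\]
The sheaf $\cF(\Lie U)$ is a sum of copies of $\Qlb(1)$. The fan defines a torus embedding $\Xi\subset\bar\Xi$ over $B$, and we have the following.

\begin{itemize}
\item[(T1)] Each $\bar S$ receives a finite surjective $Z$-morphism from the closure $\tilde S$ of a stratum of $\bar\Xi$. The variety $\tilde S$ is a bundle of complete simplicial toric varieties over a union of components of $B$.
\item[(T2)] The completion of $\bar X$ along $S$ is the quotient by a finite group of the completion of $\bar\Xi$ along the corresponding stratum. This holds over $E$, compatibly with change of level and with the complex analytic charts \cite[Th.~12.4]{P1}. Consequently, on the punctured completion, $\cF(V)$ pulls back to the sheaf on $\Xi$ attached to $V|_P$.
\end{itemize}

\subsection{Integral models}

Let $F$ be a finite extension of the completion of $E$ at a place above $p$, and $\cO$ its ring of integers. A \emph{model} of $X^*$ is a normal, flat, separated $\cO$-scheme $\cX^*$ of finite type with generic fibre $X^*_F$.

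Let $\cX^{\leq n}$ be the closure of $X_F^{\leq n}$ in $\cX^*$, and put
\[
\cX^{(n)}=\cX^{\leq n}\smallsetminus\cX^{\leq n-1},\qquad \cX=\cX^{(d)}.
\]
For a stratum $Z$ of dimension $n$, let $\cZ$ be the closure of $Z_F$ in $\cX^{(n)}$. All these subschemes are taken reduced. We say that $\cX^*$ is \emph{stratified} if the $\cZ$ are pairwise disjoint.

\begin{definition}\label{def:hecke}
A model $\cX^*$ is \emph{compatible with} $g\in G(\Af)$ if its normalization $\cX^*_{K(g)}$ in $X^*_{K(g),F}$, taken along $c_1$, has the following properties:
\begin{itemize}
\item[(S)] it is stratified;
\item[(H)] the map $c_2$ extends to a finite morphism $\cX^*_{K(g)}\to\cX^*$.
\end{itemize}
A \emph{Hecke model} is a model compatible with every $g\in G(\Af^p)$.
\end{definition}

\begin{example}\label{ex:hecke}
For Hodge type, at every prime and every level at $p$, the minimal compactifications of Madapusi Pera \cite[\S5]{Ma} are stratified and carry the action of $G(\Af^p)$. The Hecke maps preserve the ample Hodge bundle, so they are finite. These are thus Hecke models. So are, for the same reason, the parahoric Siegel models of \cite{St2}. The models of abelian type of \cite[Th.~B]{Wu} are stratified, and are deduced from those of Hodge type by finite quotients and twists that respect the prime-to-$p$ Hecke action. They too are Hecke models. In these examples $\cZ$ is a finite quotient of an integral model of $M$; see also \cite{MW}.
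\end{example}

\section{Local Hecke correspondences}\label{sec:hecke}

We put Looijenga's operator \cite{Lo} in adelic form, so that it is defined over $E$, and we establish its algebraic properties.

\begin{proposition}\label{prop:local}
Let $Z$ be a boundary stratum. For almost every prime $q$ there are an element $g\in G(\Q_q)$ and a stratum $Z'$ of $X^*_{K(g)}$ with the following properties.
\begin{enumerate}
\item[(i)] The map $c_1$ is \'etale along $Z'$, and $c_1,c_2$ induce the same isomorphism $Z'\to Z$.
\item[(ii)] Near $Z(\C)$, the map $c_2c_1^{-1}$ is induced by the action on $D$ of $a=\lambda(t)$, where $t>1$ is a power of $q$.
\item[(iii)] The local degree of $c_2$ along $Z'$ is a power of $q$.
\item[(iv)] The endomorphism $(c_1^*)^{-1}c_2^*$ of the conormal sheaf of $Z$ is nilpotent at the generic points of $Z$.
\end{enumerate}
\end{proposition}

We call such a $g$ a \emph{contracting element} for $Z$ at $q$.

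\begin{proof}
Conjugation by $\lambda$ extends to a morphism $\mathbb A^1\times Q\to Q$. We spread it out over an open subset of $\Spec\Z$. Thus, for almost all $q$, we have $K=K_qK^q$, and conjugation by $\lambda(q)$ maps $K_q\cap Q(\Q_q)$ into itself.

The element $\lambda(q)$ lies in a compact subgroup of $G(\Af^q)$. So there is a power $t>1$ of $q$ such that the component $a^q$ of $a=\lambda(t)$ away from $q$ lies in $K^q$. Put $g=a_q^{-1}$. Then
\[
K(g)\cap Q(\Af)=K\cap Q(\Af).
\]
Let $Z'$ be the stratum of level $K(g)$ defined by the same data as $Z$. By \ref{ss:min}, $c_1$ is \'etale along $Z'$ and maps it isomorphically onto $Z$. If $y\in P(\Af)$ commutes with $\lambda$, then
\[
c_2[x,y]=[x,ya_q^{-1}]=[ax,ya^q]=[ax,y].
\]
Since $a$ acts trivially on the boundary component, this proves (i) and (ii).

The local degree of $c_2$ at $[z,y]$ is $[\Gamma_z:a\Gamma_za^{-1}]$. The two groups have the same image in $Q/N$, where $a$ is central. The index is therefore
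\[
[\Gamma\cap N(\Q):a(\Gamma\cap N(\Q))a^{-1}]=\det(\mathrm{Ad}(a)\mid\Lie N).
\]
This proves (iii).

We check (iv) over $\C$. Let $\zeta'$ be a generic point of $Z'_\C$, and $\zeta$ its image. Choose a rational ray $\R_{>0}\rho$ in $C$. It defines a boundary divisor on a suitable toroidal compactification of $X_{K(g),\C}$, and hence a divisorial valuation $\nu$ centred at $\zeta'$.

Let $h$ be a function regular at $\zeta$. Pull it back to $D$ near a general point of $D_Z$, and write $h=\sum_\chi h_\chi$ for its Fourier expansion under $U(\R)$. This is the Laurent expansion in the toric coordinates. With a suitable normalization of $\nu$ we thus have
\[
\nu(c_1^*h)=\min\{\chi(\rho):h_\chi\neq0\}.
\]
By (ii), $c_2^*h=h\circ a$, and $h_\chi\circ a$ has frequency $t^2\chi$. Hence $\nu(c_2^*h)=t^2\nu(c_1^*h)$.

By Izumi's theorem \cite{Re}, a divisorial valuation centred at the maximal ideal of a local ring of a normal variety defines the same topology as that ideal. So $\nu$ extends by continuity to $\hat\cO_{\zeta'}$ and defines its topology. Identify $\hat\cO_\zeta$ with $\hat\cO_{\zeta'}$ by $c_1^*$. The endomorphism $(c_1^*)^{-1}c_2^*$ of this ring multiplies $\nu$ by $t^2$. One of its powers therefore sends the maximal ideal into its square.
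\end{proof}

If $K_q$ acts trivially on a coefficient module $L$, the actions of $k$ and $g^{-1}kg$ on $L$ agree for $k\in K(g)$. We obtain a canonical isomorphism
\begin{equation}\label{eq:u}
u:c_2^*\cF(L)\xrightarrow{\ \sim\ }c_1^*\cF(L).
\end{equation}
For $q\neq\ell$ this applies to $\cF(V)$. In the uniformization by $D$, the map $u$ from the fibre at $ax$ to the fibre at $x$ is then $a^{-1}:V\to V$.

\section{Nearby cycles and restriction to the boundary}\label{sec:restr}

The argument of this section uses only finitely many Hecke correspondences. We record this in a definition.

\begin{definition}\label{def:adm}
Let $q\neq\ell$ be a prime. A model of $X_K^*$ is \emph{$q$-admissible} if it is the normalization of a stratified model $\cX_0^*$ of some neat level $K_0=K_qK_0^q$, such that:
\begin{itemize}
\item $K_q\subset K\subset K_0$;
\item for each boundary stratum of $X^*_{K_0}$, the model $\cX_0^*$ is compatible with one contracting element at $q$.
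\end{itemize}
It is \emph{admissible} if it is $q$-admissible for some $q\neq\ell$.
\end{definition}

\begin{example}\label{ex:adm}
(a) A Hecke model is $q$-admissible for almost all $q$, with $K_0=K$.

(b) Take any Shimura datum and any neat level $K_0$. Choose two large primes $q_1,q_2$, and contracting elements at $q_1$ and $q_2$ for every boundary stratum. For some integer $N_0$, the variety $X^*_{K_0}$ and these finitely many correspondences spread out to normal projective schemes and finite maps over $\cO_E[1/N_0]$. Enlarging $N_0$, we may assume that the intersections of closures of strata are flat, which gives (S). We may also assume that $q_1q_2$ divides $N_0$, and that $K_0=K_{0,p}K_0^p$ for $p\nmid N_0$.

Now let $p\nmid N_0$, and let $K_p$ be any open subgroup of $K_{0,p}$. The normalization at level $K_pK_0^p$ gives a projective model at each place above $p$. It is admissible for every $\ell\neq p$, since one of $q_1,q_2$ differs from $\ell$.
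\end{example}

Let $k_n$ be the inclusion of $X^*\smallsetminus X^{\leq n}$ in $X^*$. We say that a complex on $X^*$ is \emph{derived from} a coefficient module $L$ if it is obtained from $j_!\cF(L)$ by finitely many applications of the functors
\begin{equation}\label{eq:ops}
k_{n!}k_n^*,\qquad k_{n*}k_n^*,\qquad\tau_{\leq m}.
\end{equation}
Examples are $j_!\cF(L)$, $j_*\cF(L)$ and Deligne's complex
\[
\tau_{\leq d-1}k_{0*}k_0^*\ \cdots\ \tau_{\leq0}k_{d-1*}k_{d-1}^*\ j_!\cF(L).
\]
If $L$ is a lattice in $V$, the last one is an integral form of $\IC(V)$ \cite[2.1.11]{BBD}. The functors \eqref{eq:ops} are additive and commute with \'etale localization. They also commute with direct image by a finite map, when the source carries the inverse image of the filtration $X^{\leq n}$.

For a complex $A$ on $X^*_F$, consider the Galois-equivariant base change map on the geometric special fibre of $\cX^{(n)}$:
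\begin{equation}\label{eq:bc}
(\RPsi_{\cX^*}A)|_{\cX^{(n)}}\longrightarrow\RPsi_{\cX^{(n)}}(A|_{X^{(n)}}).
\end{equation}
To study its stalks at closed points, we may replace $\cO$ by the completion of its maximal unramified extension. This preserves normality and reducedness. We do so in the next two proofs.

\begin{lemma}\label{lem:necessary}
Let $\cX^*$ be any model. If \eqref{eq:bc} is an isomorphism for all $n$ when $A$ is the constant sheaf $\Lambda$, then $\cX^*$ is stratified.
\end{lemma}

\begin{proof}
Let $R$ be the henselization of $\cX^*$ at a closed point $x$ of the special fibre of $\cX^{(n)}$. Take the inertia invariants in degree $0$ of the stalk of \eqref{eq:bc} at $x$. We find that $\Spec R[1/p]$ has as many connected components as the inverse image of $X^{(n)}$ in it. Since $R$ is a domain, this inverse image is connected. So only one stratum of dimension $n$ has $x$ in its closure.
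\end{proof}

\begin{theorem}\label{thm:restr}
Let $\cX^*$ be a $q$-admissible model, and $L$ a coefficient module on which $K_q$ acts trivially. Then \eqref{eq:bc} is an isomorphism for every $n$ and every complex $A$ derived from $L$. Moreover $\cX^*$ is stratified.
\end{theorem}

\begin{proof}
Suppose first that $K=K_0$. Let $Z$ be a boundary stratum of dimension $n$, and $x$ a closed point of the special fibre of $\cZ$. The contracting element for $Z$ gives finite maps $c_1,c_2:\cX'^*\to\cX^*$ and a stratum $Z'$.

\emph{Step 1: the local degrees.} The maps $c_1$ and $c_2$ agree on the closure of $Z'$, and map it onto the closure of $Z$. Choose a point $x'$ of the former above $x$. Since $c_1$ maps $\cX'^{\leq n-1}$ into $\cX^{\leq n-1}$, the point $x'$ lies in $\cZ'$. By (S), $Z'$ is the only stratum of dimension at most $n$ whose closure contains $x'$.

Let $R$ and $R'$ be the henselizations at $x$ and $x'$. Each $c_i$ induces a finite surjection $\Spec R'\to\Spec R$ of normal integral schemes. Its degree is the sum of the local degrees at the points of any geometric fibre. Take the fibre over a geometric point lying over $Z$. By the preceding paragraph, all its points lie over $Z'$. As $Z'\to Z$ is an isomorphism, the fibre has exactly one point. By Proposition~\ref{prop:local}, the degree of $c_1$ is $1$, and the degree $\delta$ of $c_2$ is a power of $q$. Since $R$ is normal, $c_1^*:R\to R'$ is an isomorphism. Thus $c_1$ is \'etale at $x'$.

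\emph{Step 2: the contraction.} For a small connected \'etale neighbourhood $\cU_2$ of $x$, the component $\cU_1$ of $c_2^{-1}(\cU_2)$ through $x'$ has no other point above $x$, and $c_1$ is \'etale on it. We view $\cU_1$ as an \'etale neighbourhood of $x$ through $c_1$. Let $\phi:\cU_1\to\cU_2$ be the finite map of degree $\delta$ induced by $c_2$.

The isomorphism $c_1^*$ identifies the ideal $I$ of $\cZ$ with that of $\cZ'$. Indeed, both subschemes are reduced and flat, and their generic fibres correspond by Step~1. As $c_1=c_2$ on $\cZ'$, the endomorphism $\phi^*=(c_1^*)^{-1}c_2^*$ preserves $I$ and is the identity modulo $I$. A minimal prime $\fp$ of $I$ lies over a generic point of $Z$, so $\phi^*$ is nilpotent on $\fp R_\fp/\fp^2R_\fp$ by Proposition~\ref{prop:local}(iv). By Lemma~\ref{lem:chev}, $\phi$ is a contraction onto $\cZ$.

\emph{Step 3: the vanishing.} Over the open stratum of the generic fibre, $\phi$ is finite \'etale of degree $\delta$, and $\phi^*\cF(L)\simeq\cF(L)$ by \eqref{eq:u}. Since $\delta$ is invertible in $\Lambda$, the trace makes $(j_!\cF(L))|_{\cU_2}$ a direct summand of $\phi_*((j_!\cF(L))|_{\cU_1})$.

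On generic fibres we have $c_1^{-1}(X^{\leq m})=c_2^{-1}(X^{\leq m})$ for all $m$. So the functors \eqref{eq:ops} commute with $\phi_*$, and every complex derived from $L$ has the same direct summand property. This holds in particular for $k_{n!}k_n^*A$, which vanishes on the closure of $Z$ in the generic fibre. By Proposition~\ref{prop:vanish},
\[
(\RPsi\,k_{n!}k_n^*A)_x=0.
\]
Up to a shift, this is the stalk at $x$ of the cone of \eqref{eq:bc}.

\emph{Step 4: deeper level.} For general $K$, let $f:\cX^*\to\cX_0^*$ be the finite normalization map. Since $\cX_0^*$ is normal, going-down gives $f^{-1}(\cX_0^{\leq n})=\cX^{\leq n}$ as sets. The sheaf $f_*\cF(L)$ comes from an induced coefficient module, on which the normal subgroup $K_q$ of $K_0$ acts trivially. The complex $f_*A$ is derived from this module. The image under $f_*$ of the map \eqref{eq:bc} for $A$ is the map \eqref{eq:bc} for $f_*A$, which is an isomorphism. We conclude because $f_*$ is conservative.

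Finally, $X^*$ is normal, so its constant sheaf is $\tau_{\leq0}j_*\Lambda$. This is derived from the trivial module, and Lemma~\ref{lem:necessary} shows that $\cX^*$ is stratified.
\end{proof}

For a Hecke model the theorem applies to every coefficient module, since $K_q$ acts trivially on it for almost all $q$. We also obtain, for all admissible models, the commutation statements of \cite{St1,LS1,LS2,Wu}.

\begin{corollary}\label{cor:comm}
On an admissible model, $\RPsi$ commutes with the functors $j_!$, $j_*$ and $j_{!*}$ applied to $\cF(V)[d]$.
\end{corollary}

\begin{proof}
Recall that $\RPsi$ is exact for the perverse t-structures and commutes with duality \cite[\S4]{Il}. The case of $j_!$ is Theorem~\ref{thm:restr}, and that of $j_*$ is its dual.

Let $A=\IC(V)[d]$. For $n<d$, the restriction of $A$ to $X^{(n)}$ lies in negative perverse degrees. By Theorem~\ref{thm:restr}, so does the restriction of $\RPsi A$ to the special fibre of $\cX^{(n)}$. Applying this to $V^\vee$ gives the same bound for the dual of $\RPsi A$. These two bounds characterize the intermediate extension.
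\end{proof}

\section{Splitting the intersection complex along a stratum}\label{sec:split}

We now work over $E$. For a boundary stratum $i:Z\hookrightarrow X^*$ of codimension $c$, put
\[
\cI^n_Z(V)=\cH^n(i^*\IC(V)).
\]
This sheaf vanishes unless $0\leq n<c$. Its fibres are the local intersection cohomology groups of $X^*(\C)$. These are computed in \cite{GHMN}, in terms of $H^\bullet(\Lie N,V)$ and the weighted cohomology of an arithmetic quotient of $C$.

\begin{theorem}\label{thm:split}
The sheaves $\cI^n_Z(V)$ are automorphic, and there is an isomorphism
\[
i^*\IC(V)\simeq\bigoplus_n\cI_Z^n(V)[-n]\qquad\text{in }D^b_c(Z,\Qlb).
\]
\end{theorem}

We shrink $X^*$ so that $Z$ is closed, and use the notation of \ref{ss:tor}. Put $\cL=\cF(V)$ and
\[
\cP=J_{!*}(\cL[d])|_Y[-1].
\]
The inclusion $k$ of the complement of the divisor $Y$ is affine. So $\cP$ is perverse, and it is the kernel of $k_!k^*J_{!*}(\cL[d])\to J_{!*}(\cL[d])$. Since $k_!$ is exact, the source of this map is a quotient of $J_!\cL[d]$. Thus $\cP$ is a subquotient of $J_!\cL[d]$.

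Choose a contracting element for $Z$ at a prime $q\neq\ell$, with associated $a=\lambda(t)$. The element $a$ acts on $U$ by a homothety, so it preserves every cone. Hence $c_2c_1^{-1}$ lifts to a holomorphic map $\phi$ from a neighbourhood of $Y(\C)$ to $\bar X(\C)$. In suitable local coordinates, $\phi$ raises the equations of the boundary components to the power $t^2$ and leaves the other coordinates unchanged.

On the pull-back of $\bar X$ by $c_1$, the map $\phi$ is a rational map defined over $E$. It is holomorphic near $Y$, hence regular there. It therefore induces a finite $Z$-endomorphism of $Y$ over $E$, with $\phi^{-1}(\bar S)=\bar S$ for all $S$.

Intermediate extension commutes with finite direct images. We apply this to the normalization of $\bar X$ along $c_2$, which contains a neighbourhood of $Y$ as an open subset by Zariski's main theorem. By adjunction, \eqref{eq:u} then induces a morphism $u:\phi^*\cP\to\cP$ over $E$.

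Let $W_kV$ be the sum of the eigenspaces of $a^{-1}$ in $V$ with eigenvalues $t^e$, $e\leq k$. This filtration is stable under $Q$, and $(\Lie U)W_kV\subset W_{k-2}V$. Each $\Gr_kV$ is a representation of $G_Z$.

\begin{lemma}\label{lem:filt}
The sheaf $\cP$ has a finite increasing filtration by perverse subsheaves $W_m\cP$, defined over $E$ and preserved by $u$, such that
\[
\Gr_m\cP=\bigoplus_{S\subset Y}\cL_{S,m}[\dim S]
\]
with $\cL_{S,m}$ lisse on $\bar S$. Let $r$ be the codimension of $S$ in $\bar X$. The pull-back of $\cL_{S,m}$ to $\tilde S$ comes from a direct summand of the sheaf $\cF(\Gr_{m+r}V)$ on $M$, and $u$ acts on this summand by $t^{m+r}$.
\end{lemma}

\begin{proof}
We first work on a complex neighbourhood of $Y$, where $W_\bullet V$ defines a filtration of $\cL$. Consider a polydisc centred at a point of $Y$, with boundary $x_1\cdots x_s=0$. The logarithms $\xi_1,\dots,\xi_s$ of the local monodromies lie in $\Lie U$.

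We use the description of \cite{GGM}. Unipotent perverse sheaves on this polydisc are equivalent to systems of vector spaces $\Phi_I$, for $I\subset\{1,\dots,s\}$, with maps
\[
\mathrm{can}_i:\Phi_I\to\Phi_{I\cup\{i\}},\qquad \mathrm{var}_i:\Phi_{I\cup\{i\}}\to\Phi_I\qquad(i\notin I).
\]
Maps with different indices commute, and $\mathrm{var}_i\,\mathrm{can}_i$ is nilpotent. The space $\Phi_I$ is obtained by taking vanishing cycles along the $x_i$ with $i\in I$, and nearby cycles along the others. For $J_!\cL[d]$ we have $\Phi_I=V$, $\mathrm{can}_i=\mathrm{id}$ and $\mathrm{var}_i=\xi_i$.

Put $W_m\Phi_I=W_{m+|I|}V$. Since $\xi_i$ lowers the filtration of $V$ by $2$, both $\mathrm{can}_i$ and $\mathrm{var}_i$ send $W_m$ into $W_{m-1}$. So $W_m$ is a perverse subsheaf, and all the maps vanish on $\Gr_m$. The subsheaf $W_m$ is the largest one whose image in $J_!(\cL/W_{m+e}\cL)[d]$ is supported in codimension greater than $e$, for every $e\geq0$. It is thus independent of the coordinates, and the local filtrations glue.

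Give the subquotient $\cP$ the induced filtration. All the maps $\mathrm{can}_i$ and $\mathrm{var}_i$ vanish on $\Gr_m\cP$. It is therefore, canonically, a direct sum of shifted local systems $\cL_{S,m}$ on the $\bar S$. On the systems above, $\phi^*$ keeps the spaces $\Phi_I$ and the maps $\mathrm{can}_i$, and multiplies $\mathrm{var}_i$ by $t^2$. The map $u$ is given on each $\Phi_I=V$ by $a^{-1}$. It preserves the filtration and acts on $\Gr_m\Phi_I$ by $t^{m+|I|}$. This proves the lemma over $\C$.

It remains to descend to $E$. For each stratum $S$ of $Y$, of codimension $r$, choose equations over $E$ for the $r$ boundary branches along a dense open subset of $S$. Let $\Phi_S$ and $\psi_S$ be the corresponding iterated unipotent vanishing and nearby cycle functors. They are exact, defined over $E$, and compatible with their complex counterparts. We have
\[
\Phi_S(J_!\cL[d])=\psi_S\cL[d-r].
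\]
By (T2), the filtration $W_\bullet V$ of $\psi_S\cL$ is defined over $E$. The pull-back of its $k$-th graded piece to $\tilde S$ comes from $\cF(\Gr_kV)$ on $M$. Hence $\Phi_S(W_m\cP)$ is Galois stable in $\Phi_S(\cP)$.

A subobject of $\cP_{\bar E}$ is determined by its images under the $\Phi_S$. Indeed, these functors are exact, and a nonzero subquotient is detected by a stratum that is open in its support. So $W_m\cP$ is Galois stable and descends to $E$. So does the decomposition of $\Gr_m\cP$ by supports.

Finally, $\cL_{S,m}$ is generically a subquotient of $\Gr_{m+r}\psi_S\cL$. The fibres of $\tilde S\to M$ are geometrically irreducible, $\tilde S$ is normal, and $\cF(\Gr_{m+r}V)$ is semisimple. So the pull-back of $\cL_{S,m}$ to $\tilde S$ comes from a direct summand of that sheaf.
\end{proof}

Since $\pi\phi=\pi$ on $Y$, the map $u$ induces an endomorphism of the filtered complex $\cC=\pi_*\cP$ on $Z$. We still denote it by $u$.

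\begin{lemma}\label{lem:eigen}
The sheaf $\cH^n(\Gr_m\cC)$ is automorphic, and $u$ acts on it by $t^{m+n+d}$.
\end{lemma}

\begin{proof}
Let $\tilde f:\tilde S\to M$ be the projection. The rational cohomology ring of a complete simplicial toric variety is generated by the classes of its boundary divisors. By the Leray--Hirsch theorem, $\mathrm R^b\tilde f_*\Qlb$ is thus a quotient of a sum of sheaves $\mathrm R^{b-2e}f_*\Qlb(-e)$, indexed by monomials of degree $e$ in these divisors. By \ref{ss:tor}, these sheaves come from representations of $G_Z$.

The map induced by $a$ multiplies the divisor classes by $t^2$. On the fibres of $B\to M$ it is affine, with linear part $t$. So it acts on $\mathrm R^b\tilde f_*\Qlb$ by $t^b$.

By the trace for the finite map $\tilde S\to\bar S$, pull-back embeds $\mathrm R^b\pi_*\cL_{S,m}$ in the corresponding direct image from $\tilde S$. This embedding commutes with $u$. By Lemma~\ref{lem:filt} and the projection formula, $\mathrm R^b\pi_*\cL_{S,m}$ is automorphic, and $u$ acts on it by $t^{m+r+b}$. It contributes to $\Gr_m\cC$ in degree $n=b-(d-r)$, and then $m+r+b=m+n+d$.
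\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
We regard $\cC$ as an object of the filtered derived category of pro-\'etale $\Qlb$-sheaves on $Z$. This category has a t-structure whose heart is the category of bounded complexes of sheaves. On the heart, forgetting the filtration is the usual functor to the derived category (\cite[3.1.8]{BBD}, \cite[Appendix]{Be}). The $w$-th cohomology object of $\cC$ for this t-structure is the complex
\[
\mathcal E_w=\bigl(\cdots\to\cH^{w-m}(\Gr_m\cC)\to\cH^{w-m+1}(\Gr_{m-1}\cC)\to\cdots\bigr).
\]

By Lemma~\ref{lem:eigen}, $u$ acts on $\mathcal E_w$ by the scalar $t^{w+d}$. The connecting map $\mathcal E_w[-w]\to(\tau_{<w}\cC)[1]$ of this t-structure commutes with $u$. But $u-t^{w+d}$ is zero on its source and invertible on its target. So the connecting map vanishes, and $\cC\simeq\bigoplus_w\mathcal E_w[-w]$. Each $\mathcal E_w$ is a complex in the semisimple category of automorphic sheaves. Hence $\cC$ is a direct sum of shifted automorphic sheaves.

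We now apply the decomposition theorem to the projective map $\pi$ and the geometrically semisimple perverse sheaf $J_{!*}(\cL[d])$. It states that relative hard Lefschetz holds and that the perverse direct images are geometrically semisimple (\cite{Sa} for polarizable variations of Hodge structure, \cite{Moc} in general). The Lefschetz operator is defined over $E$. By Deligne's criterion \cite{De}, $\pi_*J_{!*}(\cL[d])$ is therefore the sum of its shifted perverse cohomology sheaves over $E$. The decomposition of ${}^p\cH^0$ by supports is canonical, so it too is defined over $E$. Its summand with full support is $\IC(V)[d]$.

By proper base change, $i^*\IC(V)$ is a direct summand of $\cC'=\cC[1-d]$. Its cohomology sheaves are thus automorphic. The composites
\[
\cI^n_Z(V)[-n]\longrightarrow\cH^n(\cC')[-n]\longrightarrow\cC'\longrightarrow i^*\IC(V)
\]
induce the identity on $\cH^n$, and their sum is the required isomorphism.
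\end{proof}

\section{Intermediate extension at the boundary}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Consider any Shimura datum, any neat level and any primes $\ell\neq p$. Let $\cX^*$ be an admissible model of $X^*$, for instance a Hecke model. Let $i:\cZ\hookrightarrow\cX^*$ be a boundary stratum of codimension $c$. For every $V$ there are isomorphisms
\[
i^*j_{!*}\RPsi_{\cX}\bigl(\cF(V)[d]\bigr)\ \simeq\ i^*\RPsi_{\cX^*}\bigl(\IC(V)[d]\bigr)\ \simeq\ \bigoplus_{n=0}^{c-1}\RPsi_\cZ\bigl(\cI^n_Z(V)\bigr)[d-n]
\]
in the derived category of constructible $\Qlb$-sheaves on the geometric special fibre of $\cZ$ with a continuous compatible action of $\mathrm{Gal}(\bar F/F)$. The sheaves $\cI^n_Z(V)$ are automorphic. In particular, the perverse cohomology of this complex in degree $n-c$ is $\RPsi_\cZ(\cI^n_Z(V)[\dim Z])$.
\end{theorem}

\begin{proof}
The first isomorphism is Corollary~\ref{cor:comm}. By Theorem~\ref{thm:restr}, $\cZ$ is open and closed in $\cX^{(d-c)}$, and the middle term is $\RPsi_\cZ(i^*\IC(V))[d]$. We conclude by applying $\RPsi_\cZ$ to Theorem~\ref{thm:split}. The last assertion follows from the perverse exactness of $\RPsi_\cZ$.
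\end{proof}

\begin{remark}
The alternating sum $\sum_n(-1)^n[\cI^n_Z(V)]$ is the class of $i^*\IC(V)$ on the generic fibre. For Siegel varieties, Morel computes it at almost all primes as a sum over flags of isotropic subspaces (\cite[\S4.2]{Mo1}, \cite[\S1.4]{Mo2}). By Chebotarev's theorem her formula holds over $E$. Inserting it in Theorem~\ref{thm:main} gives Stroh's formula at parahoric level, and the corresponding formula at every other level.
\end{remark}

\begin{corollary}\label{cor:trace}
Suppose moreover that the $\cI^n_Z(V)$ extend to lisse sheaves on $\cZ$. Let $x$ be a closed point of the special fibre of $\cZ$, and $F_x$ the corresponding unramified extension of $F$. For every $m$ there is an isomorphism of representations of $\mathrm{Gal}(\bar F/F_x)$
\[
\bigl(\mathrm R^m\Psi_{\cX^*}\IC(V)\bigr)_{\bar x}\ \simeq\ \bigoplus_n\ \bigl(\mathrm R^{m-n}\Psi_\cZ\Qlb\bigr)_{\bar x}\otimes\cI^n_Z(V)_{\bar x},
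\]
where inertia acts trivially on the second factors.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:main} and the projection formula $\RPsi_\cZ(\cI^n_Z(V))=\RPsi_\cZ(\Qlb)\otimes\cI^n_Z(V)$.
\end{proof}

The hypothesis of the corollary holds for Siegel varieties with principal level away from $p$ and parahoric or principal level at $p$. In these cases $Z=M$ is a smaller Siegel variety. Its automorphic sheaves are built from Tate twists and the Tate module of an abelian scheme over $\cZ$.

At parahoric level, the theorem of Haines and Ng\^o \cite{HN} applies to $\cZ$. For $x\in\cZ(\mathbb F_{p^r})$ it gives
\[
\mathrm{Tr}^{\rm ss}\bigl(\mathrm{Frob}_{p^r}\mid(\RPsi\,\IC(V))_{\bar x}\bigr)=p^{r\dim Z/2}\,z_Z(x)\sum_n(-1)^n\,\mathrm{Tr}\bigl(\mathrm{Frob}_{p^r}\mid\cI^n_Z(V)_{\bar x}\bigr),
\]
where $z_Z$ is the Bernstein function of the stratum. This is \cite[Cor.~9.3]{St1}. The exponent there should be read with $\dim Z$ in place of $d$, as a cusp of a modular curve shows. Corollary~\ref{cor:trace} gives more: in each degree, it expresses the monodromy operator and the trace of every element of the Weil group through those of the smaller Siegel variety.

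\begin{remark}
Some hypothesis on the model is unavoidable. By Lemma~\ref{lem:necessary}, a model satisfying the conclusion of Theorem~\ref{thm:restr} must be stratified.

Condition (H) cannot be omitted either. Take a modular curve with good reduction, with local parameter $z$ along a cusp, and blow up the ideal $(z-p,p^2)$. The result is normal, and it is stratified at all levels prime to $p$. The cusp now specializes to a point whose tube is the annulus $|p|^2<|z-p|<1$. So $\mathrm R^1\Psi\Qlb$ is nonzero at that point, whereas the formula of Theorem~\ref{thm:main} would make it zero.
\end{remark}

\end{document}
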